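# Power savings for eigenfunction averages: microlocalization and arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact congruence hyperbolic manifold defined by a quadratic form, of any dimension $n\ge2$. We show that there is $\delta>0$ such that $L^2$-normalized joint eigenfunctions of the Laplacian and the Hecke operators, $-h^2\Delta\phi_h=\phi_h$, satisfy
$$\int_H\phi_h\,d\sigma_H=O\big(h^{\frac{1-k}{2}+\delta}\big)$$
for every closed smooth submanifold $H$ of codimension $k\geq1$. No algebraic, analytic or curvature condition is placed on $H$, and $\delta$ does not depend on $H$. The bound comes from a polynomial estimate for the mass of a Hecke eigenfunction near an arbitrary smooth hypersurface in phase space.

## 1. Introduction

Let $M$ be a compact Riemannian manifold of dimension $n$, and let
$$-h^2\Delta\phi_h=\phi_h,\qquad \|\phi_h\|_{L^2(M)}=1 .$$
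For a closed submanifold $H$ of codimension $k$, Zelditch [Zel] proved
$$\int_H\phi_h\,d\sigma_H=O\big(h^{\frac{1-k}{2}}\big),\tag{1}$$
and the round sphere shows that nothing better holds in general. In negative curvature one expects to gain a power of $h$. For instance, Reznikov [Rez] conjectured the bound $O(h^{1/2-\varepsilon})$ for closed geodesics on compact hyperbolic surfaces.

Chen and Sogge [CS] obtained $o(1)$ for geodesics on negatively curved surfaces. Canzani and Galkowski [CG1] showed that a maximal average forces mass to concentrate on the geodesics conormal to $H$. They deduced that $O$ can be replaced by $o$ in (1) for every $H$ when $M$ is an Anosov surface or has constant negative curvature. Logarithmic gains were proved under various hypotheses in [SXZ, Wym, CG2]. Those proofs propagate waves for a time of order $\log h^{-1}$, which limits the gain to a power of the logarithm.

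Power savings are known on arithmetic manifolds for certain homogeneous $H$. Among these are points in dimensions two and three [IS, BHM], geodesic segments in surfaces [Mar], and totally geodesic surfaces in three-manifolds [Hou]. This article removes the restriction on $H$. For surfaces the result reads as follows.

**Theorem 1.** *Let $M$ be a compact congruence arithmetic hyperbolic surface. There is $\delta>0$ such that, for every smooth curve $\gamma:[a,b]\to M$ with $|\gamma'|>0$, the Hecke eigenfunctions $\phi_h$ satisfy*
$$\int_a^b\phi_h(\gamma(s))\,ds=O(h^\delta),\qquad \int_a^b h\partial_\nu\phi_h(\gamma(s))\,ds=O(h^\delta),$$
*where $\partial_\nu$ is the normal derivative.*

The general statement needs some notation. Let $F\subset\mathbb R$ be a totally real number field. Let $V$ be an anisotropic quadratic space over $F$ of dimension $d=n+1\ge3$. Assume that its bilinear form $(\cdot,\cdot)$ has signature $(n,1)$ at the given embedding and is positive definite at the others. Put
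$$\mathbf G=\mathrm{SO}(V),\qquad\Gamma=\mathbf G(F),\qquad G=\mathbf G(\mathbb R),\qquad \mathbb H=\{x\in V_{\mathbb R}:(x,x)=-1\}.$$
For a compact open subgroup $K_f\subset\mathbf G(\mathbb A_f)$, set $\mathcal B=\mathbf G(\mathbb A_f)/K_f$ and
$$M=\Gamma\backslash(\mathbb H\times\mathcal B),\qquad \mathcal Y=\Gamma\backslash(G\times\mathcal B).\tag{2}$$
We take $K_f$ small enough that $M$ is a manifold. It is compact and hyperbolic, possibly disconnected, and $\mathcal Y$ is its oriented frame bundle. In even dimensions this construction gives every commensurability class of compact arithmetic hyperbolic manifolds. The surfaces in Theorem 1 are those with $n=2$.

Fix a lattice $\Lambda\subset V$ preserved by $K_f$. Outside a fixed finite set $\Sigma$ of primes, $\mathfrak p$ is odd, $\Lambda_{\mathfrak p}$ is self-dual, and $\mathrm{SO}(\Lambda_{\mathfrak p})$ is a direct factor of $K_f$. The $\mathfrak p$-component of a point of $\mathcal B$ is then a self-dual lattice $x\subset V\otimes F_{\mathfrak p}$. Its *neighbors* [Kne] are the self-dual lattices $y$ with $x/(x\cap y)\cong\mathcal O_F/\mathfrak p$. Summation over neighbors defines commuting self-adjoint operators $T_{\mathfrak p}$ on $L^2(M)$ and $L^2(\mathcal Y)$. A *Hecke eigenfunction* is an eigenfunction of all $T_{\mathfrak p}$ with $\mathfrak p\notin\Sigma$. Every Laplace eigenspace has an orthonormal basis of them.

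**Theorem 2.** *Let $M$ be as in (2). There is $\delta>0$ with the following property. Let $H\subset M$ be a smooth submanifold of codimension $1\le k\le n$, let $w\in C_c^\infty(H)$, and let $\omega\in C^\infty(H;\mathbb R)$ satisfy $|d\omega|<1$. Then the Hecke eigenfunctions $\phi_h$ satisfy*
$$\int_H w\,e^{i\omega/h}\phi_h\,d\sigma_H=O\big(h^{\frac{1-k}{2}+\delta}\big).$$
*If $k=1$, the same bound holds for $h\partial_\nu\phi_h$.*

The case of a closed $H$ with $w=1$ and $\omega=0$ is a power saving in (1). To our knowledge, no power saving valid for all smooth curves was known on any negatively curved surface. Our proof does not give a numerical value for $\delta$, and it uses the Hecke operators in an essential way.

### 1.1. A quantitative non-concentration estimate

Theorems 1 and 2 follow from an estimate that does not involve the Laplacian. We regard functions on $S^*M$ as functions on $\mathcal Y$.

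**Theorem 3.** *There are $r,C,\delta_0>0$, depending only on $M$, such that the following holds. Let $\Phi\in L^2(\mathcal Y)$ be a Hecke eigenfunction, let $Q\ge1$ and $0<\varepsilon\le1$, and let $f\in C^\infty(S^*M;\mathbb R)$ satisfy $\|f\|_{C^r}\le Q$. Then*
$$\int_{\{|f|\le\varepsilon,\ |df|\ge Q^{-1}\}}|\Phi|^2\le CQ^C\varepsilon^{\delta_0}\|\Phi\|_{L^2(\mathcal Y)}^2 .$$

We apply this to a lift of $\phi_h$ built from beams, near the geodesics conormal to $H$. The idea of controlling an average by the mass on those geodesics is that of [CG1, CG3].

### 1.2. Relation with arithmetic amplification

The scheme of spreading mass over Hecke translates and counting returns is due to Iwaniec–Sarnak [IS] and Bourgain–Lindenstrauss [BL]. Induction on dimension was introduced by Shem-Tov and Silberman [SS1], who proved qualitative non-concentration near certain algebraic varieties. Choosing the primes after fixing arithmetic data of much smaller height goes back to Blomer–Maga [BM].

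Two obstacles remain. First, a smooth hypersurface has no algebraic structure to constrain its returns. We show that, off a set of small mass, every return close to the identity is the exponential of a vector field almost tangent to the submanifold under study. These vector fields form an exact Lie algebra over a field of asymptotic numbers, of the kind introduced by Robinson [LR].

Second, for $n\ge4$, subgroups such as $\mathrm{SO}(n-1,1)$ produce too many returns for counting to succeed. This is the obstruction met in [SS2], and treated for a family of lifts in dimension four in [dFS]. We replace counting by a commutator identity in the spirit of Mourre [Mou], which needs no information on the Hecke eigenvalues.

### 1.3. Organization of the paper

Section 2 deduces Theorems 1 and 2 from Theorem 3. Section 3 proves Theorem 3, assuming one proposition and two lemmas. These are proved in Sections 4 and 5.

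## 2. From mass to averages: Proof of Theorems 1 and 2

Let $S\mathbb H$ be the unit tangent bundle, viewed as the set of pairs $(x,v)$ with $(x,x)=-1$, $(v,v)=1$ and $(x,v)=0$. Fix $(o,v_o)\in S\mathbb H$ and let $\pi:G\to S\mathbb H$ be the orbit map. Normalize Haar measure on $G$ so that it projects to the volume on $\mathbb H$. Write $h^{-2}=\lambda^2+(n-1)^2/4$.

### 2.1. A lift by beams

Let $(t,y)$ be Fermi coordinates along the geodesic through $(o,v_o)$. Fix $0\le\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and a small constant $t_0>0$. Put
$$\psi(t,y)=\chi(t/t_0)\,\chi(\lambda^{1/2}|y|/t_0)\,e^{i\lambda t},\qquad \Phi(g,\xi)=\int_{\mathbb H}\phi_h(gx,\xi)\overline{\psi(x)}\,dx .$$
Then $\Phi$ is a Hecke eigenfunction on $\mathcal Y$. Let $\varphi_\lambda$ be the spherical function. The mean value property gives
$$\int_G\Phi(g,\xi)\psi(g^{-1}x)\,dg=c_\lambda\phi_h(x,\xi),\qquad c_\lambda=\iint\overline{\psi(x)}\psi(x')\varphi_\lambda(d(x,x'))\,dx\,dx'.\tag{3}$$
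Pairing (3) with $\phi_h$ gives $\|\Phi\|_{L^2(\mathcal Y)}^2=c_\lambda$.

For $b\in S^{n-1}$, let $B_b$ be the logarithm of the Poisson kernel, normalized by $B_b(o)=0$, and put $e_b=e^{(\frac{n-1}2+i\lambda)B_b}$. The identity $\varphi_\lambda(d(x,x'))=\int e_b(x)\overline{e_b(x')}\,db$ [Hel] yields
$$c_\lambda=\int_{S^{n-1}}\Big|\int\overline\psi\, e_b\Big|^2db .$$
At the forward endpoint $b_0$ of the axis we have $B_{b_0}(t,0)=t$. By rotational symmetry, the first derivatives of $B_b(t,y)$ in $y$ and $b$ vanish at $(y,b)=(0,b_0)$. Thus $B_b=t+O(t_0^2\lambda^{-1})$ on $\operatorname{supp}\psi$ when $|b-b_0|\le t_0\lambda^{-1/2}$. For such $b$ the inner integral has size $\lambda^{-(n-1)/2}$, so
$$c_\lambda\ge c\,\lambda^{-3(n-1)/2}.\tag{4}$$

### 2.2. Proof of Theorem 2

We may assume that $w$ has small support, and lift it to $\mathbb H\times\{\xi\}$. By (3), the average equals
$$c_\lambda^{-1}\int_G\Phi(g,\xi)I(g)\,dg,\qquad I(g)=\int_H w\,e^{i\omega/h}\psi(g^{-1}x)\,d\sigma_H .$$
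The function $I$ is supported in a fixed compact set. Since $h^{-1}=\lambda+O(h)$, it is an oscillatory integral with phase $\lambda(t\circ g^{-1}+\omega)$. Each derivative of its amplitude costs $O(\lambda^{1/2})$.

The unit covectors $\zeta$ over $H$ with $\zeta|_{TH}=-d\omega$ form a manifold of dimension $n-1$, transverse to the geodesic flow. Let $\mathcal Z$ be the flow-out, for times $|t|\le 2t_0$, of its part over a small neighborhood of $\operatorname{supp}w$. It has codimension $n-1\ge1$ in $S\mathbb H$. Fix a small $\kappa>0$, and let $N$ be the set of $g$ with $\pi(g)$ within $C\lambda^{-1/2+\kappa}$ of $\mathcal Z$.

If $g\notin N$, the gradient of $t\circ g^{-1}+\omega$ along $H$ is at least $\lambda^{-1/2+\kappa}$ on the support of the amplitude. Each integration by parts gains $\lambda^{-\kappa}$, so $I(g)=O(\lambda^{-\infty})$.

If $g\in N$, the axis of the beam makes an angle with $H$ that is bounded below, so $|I(g)|\le C\lambda^{-(n-k)/2}$. The set $N$ has measure $O(\lambda^{-(n-1)(1/2-\kappa)})$. Moreover, $\mathcal Z$ lies in finitely many fixed pieces of smooth hypersurfaces, so Theorem 3 gives
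$$\int_N|\Phi|^2\le Cc_\lambda\lambda^{-\delta_0(1/2-\kappa)} .$$
By Cauchy–Schwarz and (4), the average is at most
$$C\lambda^{\frac{3(n-1)}4}\,\lambda^{-\frac{n-k}2}\,\lambda^{-\frac{n-1+\delta_0}{2}(\frac12-\kappa)}=C\lambda^{\frac{k-1}2-\frac{\delta_0}4+\frac{\kappa(n-1+\delta_0)}2}.$$
Choose $\kappa$ small in terms of $n$ and $\delta_0$. Applying $h\partial_\nu$ to (3) changes the amplitude into another with the same bounds, which gives the last assertion. ∎

### 2.3. Proof of Theorem 1

The only new terms come from the endpoints of $\gamma$ when we integrate by parts for $g\notin N$. They are $O(\lambda^{-1/2-\kappa})$. They occur only when the support of the beam contains an endpoint, which happens for a set of $g$ of measure $O(\lambda^{-1/2})$. Their contribution is therefore $O(c_\lambda^{-1/2}\lambda^{-3/4-\kappa})=O(\lambda^{-\kappa})$. ∎

## 3. Non-concentration: Proof of Theorem 3

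### 3.1. Preliminaries

We first state the main technical result. Let $\mathfrak p\notin\Sigma$ satisfy $F_{\mathfrak p}=\mathbb Q_p$, and let $e\ne0,1$ be a self-adjoint idempotent on $V\otimes\mathbb Q_p$. A point of $G\times\mathcal B$ is *split* if $e$ preserves its lattice at $\mathfrak p$. A *step* replaces that lattice by a neighbor.

**Proposition 4.** *Let $\Gamma'\subset\Gamma$ be a subgroup commuting with $e$, and let $\mathcal E\subset G\times\mathcal B$ be a $\Gamma'$-invariant Borel set of split points. Suppose that from each point of $\mathcal E$ there are at most $C_1p^{d-2}$ two-step paths that leave $\mathcal E$ and return to it. Let $\mathcal N$ be the set of points within two steps of $\mathcal E$, and let $\mathcal N'$ be its non-split part. If $p\ge p_0(d)$ and $\Phi$ is a Hecke eigenfunction with $\|\Phi\|_{L^2(\Gamma'\backslash\mathcal N)}<\infty$, then*
$$\|\Phi\|^2_{L^2(\Gamma'\backslash\mathcal E)}\le C(d,C_1)\,\|\Phi\|_{L^2(\Gamma'\backslash\mathcal N)}\,\|\Phi\|_{L^2(\Gamma'\backslash\mathcal N')} .$$

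The next lemma will verify the hypothesis on paths. We work over an algebraically closed field of characteristic zero. Call a subspace $W\subset V$ *large* if $2\dim W>d+2$. For nondegenerate $W$, we let $\mathfrak{so}(W)$ act by zero on $W^\perp$.

Let $\mathfrak l$ be the Lie algebra of a reductive subgroup of $\mathbf G$. A *block* of $\mathfrak l$ is a large nondegenerate $W$ for which $\mathfrak{so}(W)$ is an ideal of $\mathfrak l$. An ideal $\mathfrak a$ is *exceptional* if $\mathfrak aV$ is large and is either the $7$-dimensional representation of $\mathfrak a\cong\mathfrak g_2$ or the spin representation of $\mathfrak a\cong\mathfrak{so}_7$. Two large subspaces always meet, so $V$ has at most one large irreducible $\mathfrak l$-submodule. In particular, $\mathfrak l$ has at most one block.

**Lemma 5.** *Suppose that $\mathfrak l$ commutes with a self-adjoint idempotent $e\neq0,1$ and has no exceptional ideal. Let $\mu\in\mathfrak l$ be semisimple, let $\mathfrak l_i$ be the eigenspaces of $\operatorname{ad}\mu$, and put $m(\mu)=\sum_{i>0}i\dim\mathfrak l_i$. Suppose that $\mu$ does not lie in $\mathfrak{so}(W)$ for a block $W$.*

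*(a) If the nonzero eigenvalues of $\mu$ on $V$ are $2,-2$, then $m(\mu)\le d-2$.*

*(b) If they are $1,1,-1,-1$, then $m(\mu)\le d-3$.*

*Moreover, every large nondegenerate $U$ with $\mathfrak{so}(U)\subset\mathfrak l$ is contained in a block.*

We also need a supply of primes.

**Lemma 6.** *Let $P\in\mathbb Z[X]$ be monic of degree $m$. Let $D\ge2$ be an integer divisible by $P(0)$ and by the discriminant of $P$. Suppose that $D$ and the coefficients of $P$ are at most $N^{1/(4m)}$ in absolute value, where $N\ge N_0(m)$. Then $P$ has a root modulo $p$ for at least $N^{1/(5m)}$ primes $p\le N^{m+1}$ not dividing $D$.*

### 3.2. The induction

Fix $G$-invariant metrics on $G$ and $S\mathbb H$, and a norm on $\mathfrak g=\operatorname{Lie}G$. Fix a compact set $\Omega\subset G\times\mathcal B$ containing a $\Gamma$-translate of every $E\times\{\xi\}$ with $\operatorname{diam}E\le1$. Functions on $S\mathbb H$ are regarded as functions on $G$ through $\pi$. Heights are Weil heights in a fixed basis of $V$.

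For $q\ge1$, and for $\ell=0$ or $2\ell>d+2$, consider the following statement.

**$\mathrm P(q,\ell)$.** There are $r,C,\delta>0$ such that
$$\int_E|\Phi(z,\xi)|^2\,dz\le CQ^C\varepsilon^\delta\tag{5}$$
whenever $Q\geq1$, $0<\varepsilon\le1$, and:

- $\Phi$ is a Hecke eigenfunction of norm one;
- $f\in C^\infty(S\mathbb H;\mathbb R^q)$ satisfies $\|f\|_{C^r}\le Q$;
- $U\subset V$ is an $\ell$-dimensional subspace with a basis of height at most $Q$;
- $E\times\{\xi\}\subset\Omega$ is compact, and all $z\in E$ satisfy
$$|df_1\wedge\dots\wedge df_q|(z)\ge Q^{-1},\qquad |f(e^Xz)|\le\varepsilon\quad\text{for }X\in\mathfrak{so}(U_{\mathbb R}),\ |X|\le Q^{-1}.\tag{6}$$

By translation and inner regularity, $\mathrm P(q,0)$ holds for all $\xi$ and all Borel sets $E$ of diameter at most one. So Theorem 3 follows from $\mathrm P(1,0)$.

The statement is vacuous if $q>2n-1$ or $\ell>d$. It therefore suffices to prove $\mathrm P(q,\ell)$ assuming $\mathrm P(q+1,0)$ and $\mathrm P(q,\ell')$ for all admissible $\ell'>\ell$.

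Suppose that $\mathrm P(q,\ell)$ fails. For each $j$, choose data violating (5) with $r=C=j$ and $\delta=1/j$. We usually omit the index $j$. The left side of (5) is bounded, so $\varepsilon\to0$ and, for large $j$,
$$Q\le\varepsilon^{-1/j^2},\qquad \int_E|\Phi(z,\xi)|^2dz\ge\varepsilon^{1/j}.$$
Let $r,C,\delta$ now be the constants of $\mathrm P(q+1,0)$, with $\delta\le1$, and put $a=(2C+2)/\delta$. For an integer $s=s_j$, set
$$\beta_i=\varepsilon^{1/(2a^i)}\quad(0\le i\le s),\qquad \eta=\beta_s,\qquad \rho=\eta^{1/s}.$$
The letter $\Theta$ will denote quantities of the form $C(s)Q^{C(s)}$, and may change from line to line. We let $s\to\infty$ so slowly that $s+r+2\le j$, the mass of $E$ is at least $\rho$, and each of the finitely many expressions $\Theta$ below is at most $\rho^{-1/10}$.

Fix a nonprincipal ultrafilter. From now on, assertions are meant for all $j$ in some member of it. A sequence is *tame* if it is at most $\eta^{-c}$ in size for every fixed $c>0$. It is *negligible* if it is at most $\eta^c$ in size for some fixed $c>0$. Thus $Q$, $\Theta$ and $\rho^{-1}$ are tame.

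Tame real sequences modulo negligible ones form a field $\mathsf R$. Sequences in $F$ of tame height form a field $\mathsf F$. By Liouville's inequality, $\mathsf F$ embeds in $\mathsf R$. An algebraic object over $\mathsf F$ is described by finitely many coefficients, so it is represented by a sequence of objects over $F$ satisfying the same polynomial identities.

Cover $E$ by a tame number of balls and keep one of largest mass. We may then assume that
$$E\text{ lies within }\rho^4\text{ of some }z_0\in E,\qquad \int_E|\Phi(z,\xi)|^2dz\ \text{ is not negligible}.\tag{7}$$
We shall contradict (7).

### 3.3. Returns are approximate symmetries

By (6) and the inverse function theorem, $f$ can be completed to coordinates $(y,f)$ on a ball of radius $\Theta^{-1}$ about $\pi(z_0)$, with $y(z_0)=0$. These coordinates and their inverse have $C^{s+r+2}$ norm at most $\Theta$. Write $z(y)$ for the point with coordinates $(y,0)$, and put
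$$Z=\{z(y):|y|\le\rho/2\},\qquad E^+=\{z\in G:d(z,z_0)\le\rho^3,\ |f(z)|\le\varepsilon\}.$$
For $X\in\mathfrak g$, write $Xf(z)=\frac{d}{dt}\big|_{t=0}f(e^{tX}z)$.

**Lemma 7.** *For each $X\in\mathfrak g$ with $|X|\le\rho^2$ there is a Borel set $B_X\subset E^+$ with the following properties.*

*(i) $\int_{tB_X}|\Phi(z,\xi')|^2dz\le\eta^{1/2}$ for all $t\in G$ and $\xi'\in\mathcal B$.*

*(ii) If $|f(e^Xz)|\le\varepsilon$ for some $z\in E^+\setminus B_X$, then $\sup_Z|Xf|\le\eta^{1/2}$.*

*Proof.* Put $u(y)=f(e^Xz(y))$. Let $B_X$ consist of those $z\in E^+$ at which all components of $u(y(z))$ are at most $\beta_0$ in size, but some derivative of a component, of order at most $s$, exceeds $\eta$.

For such $z$, take the least $i\ge1$ for which a derivative of order $i$ exceeds $\beta_i$. There is then a derivative $v$ of order $i-1$ with $|v|\le\beta_{i-1}=\beta_i^a$ and $|\partial_yv|>\beta_i$ at $y(z)$. Extend $v$ to $S\mathbb H$ by a cutoff. Apply $\mathrm P(q+1,0)$ to $(f,v)\circ t^{-1}$, with $Q$ and $\varepsilon$ replaced by $\beta_i^{-2}$ and $2\beta_i^a$. The points belonging to a given pair $(i,v)$ have mass at most
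$$C\beta_i^{-2C}(2\beta_i^a)^\delta\le\beta_i\le\eta .$$
There are at most $\Theta$ such pairs, which proves (i).

For $z$ as in (ii), we have $|u(y(z))|\le\Theta\varepsilon\le\beta_0$. Hence all derivatives of $u$ of order at most $s$ are bounded by $\eta$ at $y(z)$. Since $\rho^s=\eta$, Taylor's formula gives $|u(y)|\le\Theta\eta$ for $|y|\le\rho$. Consequently,
$$|f(e^Xz')|\le\Theta\big(\eta+|f(z')|\big)\qquad\text{if }|y(z')|\le\rho\text{ and }|f(z')|\le\rho .$$

Fix $z'\in Z$ and put $\varphi(t)=f(e^{tX}z')$. For $0\le t\le s$ the orbit moves by $O(s\rho^2)$, so we may iterate the last inequality. This gives $|\varphi(i)|\le\Theta\eta$ for $i=0,\dots,s$. Also $|\varphi^{(s+1)}|\le\Theta|X|^{s+1}\le\Theta\eta$. Lagrange interpolation now yields $|\varphi'(0)|\le\Theta\eta\le\eta^{1/2}$. ∎

### 3.4. The group of rational symmetries

Let $\mathfrak s\subset\mathfrak g\otimes\mathsf R$ consist of the classes of tame $X$ for which $\sup_Z|Xf|$ is negligible. It is a proper subspace, because $G$ acts transitively on $S\mathbb H$.

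It is also a Lie subalgebra. Indeed, let $X,X'\in\mathfrak s$. The function $Xf$ is negligible on $Z$ and has tame second derivatives. By interpolation, its first derivatives along $Z$ are negligible. Since $X'$ is tangent to $Z$ up to a negligible error, $X'Xf$ is negligible on $Z$. The same holds for $XX'f$.

Next, $\mathfrak{so}(U)\subset\mathfrak s$. To see this, take an orthonormal basis of $\mathfrak{so}(U_{\mathbb R})$ and multiply it by $\rho^2$. By (7) and Lemma 7(i), some point of $E$ avoids the corresponding sets $B_X$. Now use (6) and Lemma 7(ii).

Let $\mathfrak n$ be the normalizer of $\mathfrak s$ in $\mathfrak g\otimes\mathsf R$. Define an algebraic group over $\mathsf R$ by
$$\mathbf S=\{g\in\mathbf G:(\operatorname{Ad}g-1)\mathfrak n\subset\mathfrak s\}.$$
Its Lie algebra is $\{X:[X,\mathfrak n]\subset\mathfrak s\}$, which lies between $\mathfrak s$ and $\mathfrak n$. For bounded $X$, the Cayley–Hamilton theorem writes $\operatorname{Ad}e^X-1$ as a polynomial in $\operatorname{ad}X$ with bounded coefficients and no constant term. Hence
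$$e^X\in\mathbf S(\mathsf R)\qquad\text{for bounded }X\in\mathfrak s.\tag{8}$$

Let $\mathbf L$ be the Zariski closure, over $\mathsf F$, of $\mathbf S(\mathsf R)\cap\mathbf G(\mathsf F)$, and let $\mathfrak l$ be its Lie algebra. Since $\mathbf L\subset\mathbf S$, we have
$$[\mathfrak l,\mathfrak l]\subset\mathfrak s .\tag{9}$$
In particular $\mathfrak l\neq\mathfrak g$, as $\mathfrak g$ is perfect. Also, for subspaces $W$ defined over $\mathsf F$,
$$\mathfrak{so}(W)\subset\mathfrak s\quad\Longrightarrow\quad\mathrm{SO}(W)\subset\mathbf L.\tag{10}$$
Indeed, the connected group $\mathrm{SO}(W)$ then lies in $\mathbf S$, and its $\mathsf F$-points are Zariski dense by the Cayley transform.

**Lemma 8.** *The group $\mathbf L$ is reductive and commutes with a self-adjoint idempotent $e\neq0,1$ defined over $\overline{\mathsf F}$. The algebra $\mathfrak l$ has no exceptional ideal. If $\ell=0$ it has no block, and if $\ell>0$ its block is $U$.*

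*Proof.* The space $V\otimes\mathsf F$ is anisotropic, so $\mathbf G(\mathsf F)$ has no nontrivial unipotent elements. Hence $\mathbf L$ is reductive.

We use the following fact. A reductive algebraic subgroup $L\subset\mathrm O(m,1)$, $m\ge2$, of smaller dimension preserves a proper nonzero nondegenerate subspace. Indeed, by Mostow's theorem [Mos], $L$ is stable under a Cartan involution, say the one fixing $o$. Let $\mathfrak m$ be the $(-1)$-eigenspace of this involution in $\operatorname{Lie}L$. Then $L$ preserves $\mathbb Ro+\mathfrak mo$. This subspace is proper, since the full $(-1)$-eigenspace generates $\mathfrak{so}(m,1)$.

Apply this to the groups $\mathbf L_j$ representing $\mathbf L$. It gives real idempotents with the required properties, of a fixed trace. Their existence is the solvability of a finite polynomial system with coefficients in $\mathsf F$. By the Nullstellensatz, that system has a solution over $\overline{\mathsf F}$.

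Suppose that $\mathfrak a$ is exceptional, and put $W=\mathfrak aV$. By uniqueness, $W$ and $\mathfrak a$ are Galois stable, so they are defined over $\mathsf F$. Since $\mathfrak a$ is irreducible on $W$, the fact above shows that $W_{\mathbb R}$ is positive definite. Thus $\mathfrak a$ generates the compact group $G_2\subset\mathrm{SO}(7)$ or $\mathrm{Spin}(7)\subset\mathrm{SO}(8)$. Both act transitively on orthonormal pairs of vectors [Har].

Let $X\in\mathfrak{so}(W)$ be tame, and let $(x,v)\in Z$. Choose an orthonormal pair in $W_{\mathbb R}$ whose span contains the projections of $x$ and $v$. Transitivity gives a tame $X'\in\mathfrak a$ that agrees with $X$ on this pair, and hence on $x$ and $v$. By (9), $\mathfrak a\subset\mathfrak s$, so $Xf(x,v)=X'f(x,v)$ is uniformly negligible. Hence $\mathfrak{so}(W)\subset\mathfrak s$, and (10) gives $\mathfrak{so}(W)\subset\mathfrak l$. This is impossible, because $\mathfrak a$ would be a proper nonzero ideal of the simple algebra $\mathfrak{so}(W)$.

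Finally, let $W$ be a block. It is defined over $\mathsf F$, so it has a basis of tame height. Since $\dim W\ge3$, (9) gives $\mathfrak{so}(W)\subset\mathfrak s$. For $X\in\mathfrak{so}(W_{\mathbb R})$ with $|X|\le\rho^4$, it follows that near $Z$ the quantity $|Xf|$ is at most $|f|$ plus a uniformly negligible error. By Gronwall's inequality, $f(e^Xz)$ is uniformly negligible for $z\in E$. So $E$ satisfies (6) for $W$, with a tame $Q$ and a negligible $\varepsilon$. If $\dim W>\ell$, then $\mathrm P(q,\dim W)$ contradicts (7).

Thus a block has dimension at most $\ell$. If $\ell>0$, then (10) and Lemma 5 show that $U$ is contained in a block, so $U$ is that block. ∎

### 3.5. An invariant set

Put $\mathbf J=\mathrm{SO}(U)$ and $\Gamma'=\mathbf L_j(F)$. By Lemma 8, $\mathbf J$ is a normal subgroup of $\mathbf L$. Define
$$\mathcal E=\Gamma'\cdot\big(\mathbf J(\mathbb R)E\times\mathbf J(\mathbb A_f)\xi\big),\qquad E'=\{e^Xz:z\in E,\ X\in\mathfrak{so}(U_{\mathbb R}),\ |X|\le\rho^4\}.$$
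By (6), $E'\subset E^+$. The *height* of $\xi'\in\mathcal B$ is the least integer $D\ge1$ with $D\Lambda\subset\xi'\Lambda\subset D^{-1}\Lambda$. There are $O(D^C)$ points of height at most $D$.

**Lemma 9.** *The set $\mathcal E$ is covered by the $\Gamma'$-translates of a tame number of sets $t_iE'\times\{\xi_i\}$. Here $t_i\in\mathbf J(\mathbb R)$, and the norms of the $t_i$ and the heights of the $\xi_i$ are uniformly tame.*

*Proof.* We may assume that $U\ne0$. Let $(t,\xi')\in\mathbf J(\mathbb R)\times\mathbf J(\mathbb A_f)\xi$, and choose $\gamma\in\Gamma$ with $\gamma(t,\xi')\in\Omega$. Let $w_1,\dots,w_b\in\xi\Lambda$ be a basis of $U^\perp$ of tame height.

These vectors are fixed by $\mathbf J$. Therefore each $\gamma w_i$ lies in $\gamma\xi'\Lambda$, which is one of finitely many lattices. It has tame size at the distinguished real place, because $\gamma w_i=\gamma tw_i$. It has tame size at the other real places, because the form is definite there. So $\gamma w_i$ has tame height.

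As in the proof of Witt's theorem, we can send $w_1,\dots,w_b$ successively to $\gamma w_1,\dots,\gamma w_b$ by reflections. Each reflection is in a difference of two vectors of tame height, and this difference is non-isotropic if it is nonzero. A reflection in a vector of $U$ corrects the determinant. We obtain $\gamma_1\in\Gamma$ of tame height with $\gamma_1^{-1}\gamma\in\mathbf J(F)\subset\Gamma'$.

The point $\gamma_1^{-1}\gamma(t,\xi')$ lies in $\gamma_1^{-1}\Omega$, so it has tame norm and height, uniformly in $(t,\xi')$. Finally, a subset of $\mathbf J(\mathbb R)$ of tame norm is covered by a tame number of left translates of $\{e^X:X\in\mathfrak{so}(U_{\mathbb R}),\ |X|\le\rho^4\}$. ∎

### 3.6. Choice of primes

**Lemma 10.** *For each fixed $c>0$ there is a set $\mathcal P$ of degree one primes of norm at most $\eta^{-c}$, with $|\mathcal P|^{-1}$ negligible, such that the following holds. At every $\mathfrak p\in\mathcal P$, the pair $(\Gamma',\mathcal E)$ satisfies the hypotheses of Proposition 4 for some idempotent, with $C_1$ independent of $j$ and $\mathfrak p$.*

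*Proof.* Take a finite extension of $\mathsf F$ over which $e$ is defined, $\mathbf L^0$ splits, and every component of $\mathbf L$ has a point. By spreading out, it has a finitely generated subring $\mathcal R\supset\mathcal O_F$ containing the coefficients of these data, such that:

- $\Lambda\otimes\mathcal R$ is self-dual;
- it is preserved by $e$, by the orthogonal projection onto $U$, and by representatives of the components of $\mathbf L$;
- $\mathbf L^0$ extends to a split reductive closed subgroup scheme of $\mathrm{SO}(\Lambda\otimes\mathcal R)$.

Choose an integral primitive element for this extension over the field of rational sequences of tame height, and clear denominators. Since $\mathcal R$ is finitely presented, we obtain homomorphisms
$$\mathcal R\to\mathbb Z[X,1/D_j]/(P_j).$$
Here $P_j$ is monic and squarefree, of fixed degree, with $P_j(0)\ne0$. Its coefficients and $D_j$ are tame. Enlarge $D_j$ to be divisible by $P_j(0)$, by the discriminant, by the primes below $p_0(d)$, and by those lying under $\Sigma$ or dividing the height of $\xi$.

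Lemma 6 supplies the required number of primes $p\nmid D_j$ modulo which $P_j$ has a root. For each of them, Hensel's lemma gives a homomorphism $\mathcal R\to\mathbb Z_p$. This determines a degree one prime $\mathfrak p$, an idempotent commuting with $\Gamma'$, and a split reductive model of $\mathbf L_j^0$ over $\mathbb Z_p$.

The $\mathfrak p$-components of points of $\mathcal E$ lie in $\mathbf L(\mathbb Q_p)\Lambda_{\mathfrak p}=\mathbf L^0(\mathbb Q_p)\Lambda_{\mathfrak p}$, so they are split. Also, $\mathcal E$ is invariant under $\mathbf J(\mathbb Q_p)$. To count two-step paths we may assume, by homogeneity, that they start at $x=\Lambda_{\mathfrak p}$. We use the description of such paths recalled in Section 4.1.

There are $O(p^{d-2})$ paths returning to $x$. Put $K_L=\mathbf L^0(\mathbb Z_p)$. By the Cartan decomposition, any other endpoint in $\mathcal E$ lies in $K_L\mu(p)x$ for one of boundedly many cocharacters $\mu$, of type (a) or (b) in Lemma 5. The set $K_L\mu(p)x$ has $O(p^{m(\mu)})$ elements [Gro]. Each is reached by one path in case (a), and by $p+1$ paths in case (b).

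If $\mu$ lies in $\mathfrak{so}(U)$, the midpoints of these paths are neighbors of $x$ in directions contained in $U$. They lie in $\mathbf J(\mathbb Q_p)x$, so the paths do not leave $\mathcal E$. Otherwise, Lemmas 5 and 8 bound the number of paths by $O(p^{d-2})$. ∎

### 3.7. End of the proof

We first claim that there is a fixed $c_1>0$ with the following property. If $\gamma\in\Gamma$ has height at most $\eta^{-c_1}$ and, for some $i$,
$$t_i^{-1}\gamma t_i=e^X,\qquad |X|\le\rho^2,\qquad \sup_Z|Xf|\le\eta^{1/2},\tag{11}$$
then $\gamma\in\Gamma'$.

If not, choose for each $j$ an element of least height that satisfies (11) and is not in $\Gamma'$. These heights are tame. We have $t_i\in\mathbf J(\mathsf R)\subset\mathbf S(\mathsf R)$, and $e^X\in\mathbf S(\mathsf R)$ by (8). Hence $\gamma\in\mathbf S(\mathsf R)\cap\mathbf G(\mathsf F)\subset\mathbf L(\mathsf F)$. This contradiction proves the claim.

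Take $\mathcal P$ from Lemma 10, with $c$ small. Let $\mathcal N_{\mathfrak p}$ and $\mathcal N_{\mathfrak p}'$ be the sets of Proposition 4, and put $\mathcal N=\bigcup_{\mathfrak p\in\mathcal P}\mathcal N_{\mathfrak p}$. We show that
$$\mathcal M:=\|\Phi\|^2_{L^2(\Gamma'\backslash\mathcal N)}\quad\text{is tame}.\tag{12}$$

By Lemma 9, $\mathcal N$ is covered by the $\Gamma'$-translates of the sets $t_iE'\times\mathcal B_i$. Here $\mathcal B_i$ consists of the points within two steps of $\xi_i$ at a single prime of $\mathcal P$.

Fix $i$, and suppose that $\gamma\in\Gamma$ maps $(t_iz,\xi')$ to $(t_iz',\xi'')$, both in $t_iE'\times\mathcal B_i$. Then $t_i^{-1}\gamma t_i=z'z^{-1}=e^X$ with $|X|\le\rho^2$, and $\gamma$ has height at most $\eta^{-Cc}$. The number of such $\gamma$, and the size of $\mathcal B_i$, are at most $\eta^{-C'c}$. The constants $C$ and $C'$ do not depend on $c$.

Remove from $E'$ all the corresponding sets $B_X$. By Lemma 7(i), the part of $t_iE'\times\mathcal B_i$ that is removed has mass at most $\eta^{1/2-2C'c}$. This is at most one if $c$ is small.

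Every $\gamma$ identifying two of the remaining points satisfies (11), by Lemma 7(ii). If $Cc<c_1$, it therefore belongs to $\Gamma'$. So the image of the remaining set in $\Gamma'\backslash(G\times\mathcal B)$ injects into $\mathcal Y$, and it has mass at most one. Summing over the tame number of indices $i$ proves (12).

The sets $\mathcal N'_{\mathfrak p}$ are pairwise disjoint, because points of $\mathcal N_{\mathfrak q}$ are split at every $\mathfrak p\in\mathcal P$ other than $\mathfrak q$. Hence one of them has mass at most $\mathcal M/|\mathcal P|$ modulo $\Gamma'$. The small set $E\times\{\xi\}$ injects into the quotient, so Proposition 4 gives
$$\int_E|\Phi(z,\xi)|^2dz\le\|\Phi\|^2_{L^2(\Gamma'\backslash\mathcal E)}\le C\,\mathcal M\,|\mathcal P|^{-1/2}.$$
The right side is negligible, contradicting (7). This proves $\mathrm P(q,\ell)$, and with it Theorem 3. ∎

## 4. A commutator estimate: Proof of Proposition 4

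In this section $x,y,z$ denote self-dual lattices in $V\otimes\mathbb Q_p$, and the other coordinates of a point of $G\times\mathcal B$ are held fixed. We write $T=T_{\mathfrak p}$. Norms are taken on $\Gamma'\backslash(G\times\mathcal B)$. The group $\Gamma'$ acts freely and preserves the measure. Hence a $\Gamma'$-invariant sum over paths has the same integral whether it is assigned to the initial or the final point.

### 4.1. Paths of two steps

The neighbors of $x$ correspond to the $O(p^{d-2})$ isotropic lines in $x/px$. If $x=\langle u,u^*\rangle\perp x_0$ with $u,u^*$ a hyperbolic pair, the neighbor in the direction $[u]$ is
$$x_{[u]}=\langle p^{-1}u,pu^*\rangle\perp x_0 .$$
A path $x,y,z$ with $z\ne x$ has one of two forms, according to the position of the two directions at $y$.

**(a)** The directions are not orthogonal. Then $z=\langle p^{-2}u,p^2u^*\rangle\perp x_0$ for a suitable decomposition of $x$, and $y$ is the only common neighbor of $x$ and $z$.

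**(b)** The directions are orthogonal. Then $z=\langle p^{-1}u_1,p^{-1}u_2,pu_1^*,pu_2^*\rangle\perp x_0$, for two orthogonal hyperbolic pairs in $x$. The common neighbors of $x$ and $z$ correspond to the $p+1$ lines in the plane $\Pi=\langle u_1,u_2\rangle\subset x/px$.

From a given $x$ there are $O(p^{2d-4})$ paths of type (a) and $O(p^{2d-5})$ of type (b).

Let $x$ be split, so that $x=x_1\perp x_2$ with $x_1=ex$. Write $d_i\ge1$ for the rank of $x_i$, and put $\tau=1-2e$. A lattice is split exactly when $\tau$ fixes it. Thus $x_{[u]}$ is split exactly when $[u]$ is *pure*, meaning that it lies in $x_1/px_1$ or in $x_2/px_2$. There are $O(p^{d-3})$ pure isotropic lines.

Call an isotropic line $[u]$ *generic* if $(eu,u)\not\equiv0\pmod p$, and let $\nu(x)$ be the number of generic lines. Since $d\ge3$, one of the $x_i$ has rank at least two. A nondegenerate form of rank $m\ge2$ over $\mathbb F_p$ takes each nonzero value at least $p^{m-1}/2$ times. It follows that
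$$\nu(x)\ge c\,p^{d-2}.\tag{13}$$

We shall use two observations.

First, let $x$ be split, and let $z$ be obtained from it by replacing hyperbolic pairs $u_i,u_i^*$ with $p^{-b}u_i,p^bu_i^*$, where $b\ge1$. Then the form $p^{2b}(e\,\cdot,\cdot)$ is integral on $z$. Modulo $p$, it has matrix $(eu_i,u_{i'})$ on the vectors $p^{-b}u_i$, and the other basis vectors lie in its radical.

When $p^2(e\,\cdot,\cdot)$ has rank one modulo $p$ on such a lattice $z$, let $\beta(z)$ be the neighbor of $z$ in the direction orthogonal to the radical. If $y$ is a generic neighbor of a split $x$, then $\beta(y)=x$. In particular, $y$ determines $x$.

Second, *a non-split lattice $y$ has at most two split neighbors.* Suppose that $x\ne x'$ are split neighbors, with $y=x_{[u]}$. The path $x,y,x'$ cannot have type (a), since $\tau$ would then fix its unique midpoint. So it has type (b). The plane $\Pi$ is $\tau$-invariant, so it is spanned by $eu$ and $(1-e)u$. Hence
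$$x'=(x_1)_{[eu]}\perp(x_2)_{[(1-e)u]},$$
and $x'$ is determined by $x$ and $y$.

### 4.2. The operator identity

Let $P$ be restriction to the split points, and put $A=PTP$. For $\psi$ supported on split points, define $\iota\psi(y)=\psi(x)$ if $y$ is a generic neighbor of a split $x$, and $\iota\psi(y)=0$ otherwise. Then $\|\iota\|\le Cp^{(d-2)/2}$.

The norm of $A$ can be much larger than this. The next lemma shows that $T$ and $A$ are nevertheless intertwined by $\iota$, up to a bounded error on the natural scale.

**Lemma 11.** *On functions supported on split points,*
$$T\iota=\nu+\iota A+R,\qquad \|R\|\le Cp^{d-2}.$$
*The function $R\psi$ is supported on non-split points within two steps of the support of $\psi$.*

*Proof.* The value $T\iota\psi(z)$ is the sum of $\psi(x)$ over the paths $x,y,z$ with $x$ split and the first step generic. Paths with $z=x$ give $\nu\psi$. In all other cases, the first observation shows that $z$ is not split. We divide these paths into four classes, and bound the squared norm of each contribution to $R\psi$ by $Cp^{2d-4}\|\psi\|^2$.

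*Class 1: type (a).* The form $p^4(e\,\cdot,\cdot)$ has rank one modulo $p$ on $z$, and the line orthogonal to its radical points to $y$. So $z$ determines $y$, and then $x=\beta(y)$. There are $O(p^{2d-4})$ endpoints for each $x$, which gives the bound.

*Class 2: type (b), with $(e\,\cdot,\cdot)$ of rank two on $\Pi$.* The preimage in $z$ of the radical of $p^2(e\,\cdot,\cdot)$ modulo $p$ is $x\cap z$. By nondegeneracy, $eu_1$ and $eu_2$ span $x/(x\cap z)\cong\Pi^*$. Hence $x=(x\cap z)+e(x\cap z)$ is determined by $z$. Each endpoint is reached by at most $p+1$ paths. The squared norm is therefore at most $C(p+1)p^{2d-5}\|\psi\|^2$.

In the remaining cases the path has type (b) and the form has rank one on $\Pi$. Choose $u_2$ in its radical. Then $\beta(z)=x_{[u_2]}$, and exactly $p$ lines in $\Pi$ are generic.

*Class 3: rank one, with $\beta(z)$ non-split.* By the second observation, $z$ determines $x$ up to two choices. The bound follows as in Class 2.

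*Class 4: rank one, with $y'=\beta(z)$ split.* Now $z=y'_{[v]}$ with $[v]$ generic, and $x=y'_{[w]}$ with $[w]$ pure and $(v,w)\equiv0$. Conversely, every such $[w]$ contributes $p$ paths. The function $\iota A\psi$ is also supported on these points $z$, and there it equals $\sum_{[w]\text{ pure}}\psi(y'_{[w]})$. The contribution of this class, minus $\iota A\psi(z)$, is therefore
$$\sum_{[w]\text{ pure}}\big(p\,\mathbf 1_{(v,w)\equiv0}-1\big)\,\psi(y'_{[w]})=f_1(v_1)+f_2(v_2).$$
Here $v=v_1+v_2$ according to the splitting of $y'$, and
$$f_i(v_i)=\sum_{\substack{0\ne w\in y_i'/py_i'\\ (w,w)=0}}e^{2\pi\sqrt{-1}\,(v_i,w)/p}\,\psi(y'_{[w]}).$$
By Plancherel's formula,
$$\sum_{v_i}|f_i(v_i)|^2\le p^{d_i}(p-1)\sum_{[w]\text{ pure}}|\psi(y'_{[w]})|^2 .$$
Given $v_i$, there are at most $2p^{d-d_i-1}$ choices of the other component that make $v$ isotropic. Each line contains $p-1$ nonzero vectors, and $f_i$ is invariant under scaling. Hence
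$$\sum_{[v]\text{ generic}}|f_1(v_1)+f_2(v_2)|^2\le Cp^{d-1}\sum_{[w]\text{ pure}}|\psi(y'_{[w]})|^2 .$$
Now integrate over $y'$. Each split point has $O(p^{d-3})$ split neighbors, so the result is at most $Cp^{2d-4}\|\psi\|^2$. ∎

### 4.3. Proof of Proposition 4

Write $T\Phi=\vartheta\Phi$ with $\vartheta\in\mathbb R$, and put $u=1_{\mathcal E}\Phi$. By Lemma 11,
$$0=\langle\Phi,(T-\vartheta)\iota u\rangle=\langle u,\nu u\rangle+\langle\Phi,\ \iota(A-\vartheta)u+Ru\rangle .\tag{14}$$
The function $\iota(A-\vartheta)u+Ru$ is supported in $\mathcal N'$. Moreover,
$$(A-\vartheta)u=P(T-\vartheta)u=P\big(1_{\mathcal E^c}T1_{\mathcal E}-1_{\mathcal E}T1_{\mathcal E^c}\big)\Phi .$$
By hypothesis, the symmetric kernel of $1_{\mathcal E}T1_{\mathcal E^c}T1_{\mathcal E}$ has row sums at most $C_1p^{d-2}$. Schur's test then gives
$$\|(A-\vartheta)u\|\le Cp^{(d-2)/2}\|\Phi\|_{L^2(\Gamma'\backslash\mathcal N)} .$$
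Inserting this, (13), and the bounds for $\iota$ and $R$ into (14), we obtain
$$c\,p^{d-2}\|u\|^2\le Cp^{d-2}\,\|\Phi\|_{L^2(\Gamma'\backslash\mathcal N)}\,\|\Phi\|_{L^2(\Gamma'\backslash\mathcal N')} .\qquad∎$$

## 5. Counting: Proof of Lemmas 5 and 6

### 5.1. Proof of Lemma 5

Identify $\mathfrak{so}(V)$ with $\Lambda^2V$, and put $V_0=\ker\mu$. The trace form is nondegenerate on $\mathfrak l$, so it pairs $\mathfrak l_i$ perfectly with $\mathfrak l_{-i}$.

**Part (a).** Let $u,u^*$ be eigenvectors for $2,-2$. Then $\mathfrak l_2=u\wedge V'$ and $\mathfrak l_{-2}=u^*\wedge V''$, where $V',V''\subset V_0$ are perfectly paired. We have $m(\mu)=2\dim V'$. If $V'$ is totally isotropic, this is at most $\dim V_0=d-2$.

Otherwise, choose a non-isotropic $v\in V'$. For $w\in V''$, the bracket of $u\wedge v$ and $u^*\wedge w$ shows that $v\wedge w\in\mathfrak l_0$. This element preserves $V'$, and it maps $v$ to $\pm\big((v,v)w-(v,w)v\big)$. So $w\in V'$. It follows that $V'=V''$, and this space is nondegenerate.

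Put $W=\langle u,u^*\rangle+V'$. The spaces $\mathfrak l_{\pm2}$ generate $\mathfrak{so}(W)$, which is therefore an ideal, and it contains $\mu$. We have $m(\mu)=2\dim W-4$. This is at most $d-2$ unless $W$ is a block, which proves (a).

For the last assertion of the lemma, run this argument with $\mu\in\mathfrak{so}(U)$. Then $V'\supset U\cap V_0$, which is nonzero and nondegenerate. So $W\supset U$, and $W$ is a block.

**Part (b).** In $\mathfrak{so}(V)$, the eigenspace of $\operatorname{ad}\mu$ for $2$ is a line. The eigenspace for $1$ has dimension $2(d-4)$, and the bracket is a symplectic form on it. If $\mathfrak l_2=0$, then $\mathfrak l_1$ is isotropic for this form, so $m(\mu)\le d-4$.

If $\mathfrak l_2\ne0$, then $\mathfrak l_{\pm2}$ and $\mu$ span a copy of $\mathfrak{sl}_2$ in a simple ideal $\mathfrak a$. The line $\mathfrak l_2$ is the highest root space of $\mathfrak a$, and $\mu$ is the corresponding coroot. Thus $m(\mu)=2h^\vee-2$, where $h^\vee$ is the dual Coxeter number of $\mathfrak a$.

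Since $\operatorname{tr}_V\mu^2=4$, the representation $W=\mathfrak aV$ has Dynkin index two, with the standard representation of $\mathfrak{sl}_m$ having index one. By Dynkin's table of indices [Dyn], the orthogonal representations of index two are, up to automorphisms of $\mathfrak a$, the following.

| $\mathfrak a$ | $W$ | $\dim W$ | $m(\mu)$ |
|---|---|---|---|
| $\mathfrak{sl}_m$ | standard $\oplus$ dual | $2m$ | $2m-2$ |
| $\mathfrak{sp}_{2m}$ | two copies of the standard | $4m$ | $2m$ |
| $\mathfrak{so}_m$, $m\ge5$ | standard | $m$ | $2m-6$ |
| $\mathfrak g_2$ | smallest nontrivial | $7$ | $6$ |
| $\mathfrak{so}_7$ | spin | $8$ | $8$ |

In the first two rows, the only self-adjoint operators on $W$ commuting with $\mathfrak a$ are scalars. The existence of $e$ forces $W\ne V$, so $m(\mu)\le\dim W-2\le d-3$.

In the third row, either $W$ is a block or $m(\mu)\le d-4$.

In the last two rows, $m(\mu)>d-3$ would force $d\le8$ or $d\le10$, respectively. Then $W$ would be large and $\mathfrak a$ would be exceptional, contrary to hypothesis. ∎

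### 5.2. Proof of Lemma 6

We use Chebyshev's argument. The polynomial $P_1(t)=P(D^2t)/P(0)$ has integer coefficients, and its values are congruent to $1$ modulo $D$. For $1\le t\le N$ we have $|P_1(t)|\le N^{m+1}$.

Let $\mathcal Q$ be the set of primes dividing one of these values. Each $p\in\mathcal Q$ is at most $N^{m+1}$ and is prime to $D$, and $P$ has a root modulo $p$. Since $p$ does not divide the discriminant, $P_1$ has at most $m$ roots modulo any power of $p$. Also, $|P_1|$ takes each value at most $2m$ times. For large $N$, these facts give
$$\tfrac12N\log N\le\sum_{t\le N}\log|P_1(t)|\le mN\sum_{p\in\mathcal Q}\frac{\log p}{p-1}+m(m+1)|\mathcal Q|\log N .$$
By Mertens' estimate, the sum over $p$ is at most $2\log|\mathcal Q|+O(1)$. If $|\mathcal Q|\le N^{1/(5m)}$, the right side is at most $\tfrac25N\log N+O(N)$. This is impossible for large $N$. ∎
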